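\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{known}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{conjecture}{Conjecture}

\newcommand{\R}{\mathbf{R}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hx}{\hat{x}}
\newcommand{\hy}{\hat{y}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ad}{Ad}
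\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Nil}{Nil}
\renewcommand{\epsilon}{\varepsilon}

\title{Essential conformal flows on closed Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be the identity component of the conformal group of a closed Lorentzian manifold of dimension $n\geq 3$, and assume that $G$ is essential. We prove that if the metric is real-analytic, then it is conformally flat. This is the Lorentzian Lichnerowicz conjecture for connected groups and analytic metrics, previously known in dimension $3$ and for finite fundamental groups. For smooth metrics, we prove that $G$ embeds locally into $O(2,n)$, which was known for its solvable radical.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article addresses two questions about the identity component of the conformal group of a closed Lorentzian manifold. The first is whether its essentiality forces the metric to be conformally flat. We show that it does for analytic metrics, in every dimension. The second is which Lie groups can occur. For smooth metrics, we show that the essential ones are locally subgroups of $O(2,n)$.

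\subsection{General context}

A group of conformal transformations of a pseudo-Riemannian manifold $(M,g)$ is \emph{inessential} if it preserves a smooth metric in the conformal class $[g]$, and \emph{essential} otherwise. By the theorem of Ferrand and Obata \cite{Fe,Ob}, the only closed Riemannian manifold with an essential conformal group is the round sphere. In Lorentzian signature, Frances constructed essential examples of infinitely many topological types \cite{Fr05}. They are all conformally flat, as predicted by the following conjecture, which goes back to D'Ambra and Gromov \cite{DG}.

\begin{conjecture}[Lorentzian Lichnerowicz conjecture]\label{conj}
A closed Lorentzian manifold of dimension $n\geq3$ with an essential conformal group is conformally flat.
\end{conjecture}

The same statement is false in signature $(p,q)$ with $p,q\geq2$ \cite{Fr15}. Write $G=\Conf(M,[g])_0$. For analytic metrics, Melnick and Pecastaing proved the conjecture when $\pi_1(M)$ is finite \cite{MP}, and Frances and Melnick proved it when $n=3$ and $G$ is essential \cite{FM3}. In arbitrary dimension, Dumitrescu, Frances, Melnick, Pecastaing and Zeghib recently obtained a local version \cite{DFMPZ}: on a closed analytic Lorentzian manifold which is not conformally flat, a conformal vector field is inessential \emph{in a neighborhood of each point}. They leave the global statement as their Conjecture 2. The locally homogeneous case is studied in \cite{Meh,LMZ}.

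For smooth metrics and $G$ essential, Pecastaing proved conformal flatness when $G$ has a non-compact Levi factor \cite{Pe18}. In \cite{Pe23}, he proved that an open subset is conformally flat when the nilradical of $G$ is not abelian, and that essential connected \emph{solvable} groups embed locally into $O(2,n)$.

\subsection{Conformal flatness}

Our main result makes no assumption on the dimension, on the topology, or on the algebraic structure of $G$.

\begin{theorem}\label{thm:main}
Let $(M^n,g)$, $n\geq3$, be a closed real-analytic Lorentzian manifold. If $\Conf(M,[g])_0$ is essential, then $(M,g)$ is conformally flat.
\end{theorem}

In particular, Conjecture 2 of \cite{DFMPZ} holds for analytic metrics. It also follows that for a closed analytic Lorentzian manifold which is not conformally flat, the Lie algebra of the conformal group belongs to the list of isometry algebras found by Adams--Stuck and Zeghib \cite{AS,Ze98}.

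Theorem \ref{thm:main} is not the whole of Conjecture \ref{conj}. We do not prove flatness for metrics which are only smooth, and we do not treat essential conformal groups with infinitely many components and inessential identity component.

\subsection{Unbounded conformal flows}

Call a conformal vector field \emph{unbounded} if its flow is not relatively compact in $\Conf(M,[g])$. The other ones are inessential, by averaging. Most of the article is devoted to the following statement.

\begin{theorem}\label{thm:flow}
Let $(M^n,g)$, $n\geq3$, be a closed real-analytic Lorentzian manifold which is not conformally flat, and let $X$ be an unbounded conformal vector field.
\begin{enumerate}
\item $X$ is nowhere time-like.
\item Near any point $p$ there is a local conformal vector field $Y$ with $[X,Y]=0$ and $g_p(X,Y)\neq0$. In particular, $X$ has no zero.
\item $X$ is inessential.
\end{enumerate}
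\end{theorem}

For Killing fields, (1) is due to Zeghib \cite[Thm.~2.7]{Ze99}.

\subsection{Embedding of the identity component}

In smooth regularity, we remove the solvability assumption from the main theorem of \cite{Pe23}.

\begin{theorem}\label{thm:embedding}
Let $(M^n,g)$, $n\geq3$, be a closed smooth Lorentzian manifold. If $\Conf(M,[g])_0$ is essential, then its Lie algebra embeds into $\so(2,n)$.
\end{theorem}

This was expected in \cite[\S1.1]{FM3}, and the Einstein universe shows that it is optimal. The proof builds on the structure results of \cite{Pe23}.

\subsection{Organization of the article}

Section \ref{s:prelim} collects the results that we quote. In Section \ref{s:collapse}, we show that conformal transformations of a non-flat closed analytic manifold cannot collapse an open set while keeping bounded derivatives. We use the holonomy sequences of Frances \cite{Fr12b}. For flows with a zero, the plane wave geometry and the foliation which appear there were found in \cite{Al,MP,DFMPZ}.

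Section \ref{s:horizon} is local. A conformal vector field with a nilpotent zero has a horizon, which is a light-like hypersurface. When two commuting fields share a horizon, we show that invariant tensors extend analytically along it, up to the roots of a quadratic polynomial. In the isometric setting, such hypersurfaces are the multiple Killing horizons of Mars, Paetz and Senovilla \cite{MPS}.

Section \ref{s:core} proves Theorem \ref{thm:flow}(2). As in \cite{FM3}, we work with the local centralizer of $X$, in which recurrence produces isotropy. If (2) fails, we find a light-like submanifold on which the flow has linear shear. Moving in the direction of the shear renormalizes the flow, as the geodesic flow renormalizes the horocycle flow. Non-flatness prevents exponential expansion in the remaining directions, so a long, almost closed orbit is turned into a short one. This is absurd. Theorems \ref{thm:flow}(3) and \ref{thm:main} follow in Section \ref{s:metric}. Section \ref{s:embedding}, which proves Theorem \ref{thm:embedding}, depends only on Section \ref{s:prelim}.

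\subsection{Notations and conventions}

$M$ is connected, and boundedness refers to an auxiliary Riemannian metric. We write $Y^\flat=g(Y,\cdot)$. For a space $\fr h$ of vector fields, $\fr h(x)$ is the space of their values at $x$, and $\fr h_x$ is the subspace of those which vanish at $x$. A conformal vector field is a \emph{null rotation} at $p$ if it vanishes at $p$ with non-zero nilpotent linear part. This linear part is then $\xi\wedge e$, with $\xi$ light-like and $e\perp\xi$ space-like, and we say that the rotation is \emph{about} $\xi$.

We denote by $W$ the covariant Weyl tensor if $n\geq4$, and the Cotton tensor if $n=3$. When $g$ is replaced by $\varrho^2g$, its components in orthonormal frames are multiplied by $\varrho^{-w_0}$, where $w_0=2$ and $w_0=3$ respectively.

\section{The Cartan connection and anterior results}\label{s:prelim}

\subsection{The Cartan connection}

We refer to \cite[\S1.6]{CS}. Let $\oo=\so(2,n)=\oo_{-1}\oplus\oo_0\oplus\oo_1$ be the usual grading. Let $P=CO(1,n-1)\ltimes\exp\oo_1$, with Lie algebra $\fr p=\oo_0\oplus\oo_1$. The conformal structure defines a principal $P$-bundle $\pi:\hat M\to M$ and a Cartan connection $\omega$ with values in $\oo$. A point of $\hat M$ is a frame, together with the $1$-jet of a metric of $[g]$ which takes the standard form in this frame. The curvature is an equivariant map $\kappa:\hat M\to\Lambda^2\oo_{-1}^*\otimes\fr p$, which vanishes over an open set exactly when this set is conformally flat.

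Conformal maps and vector fields lift to $\hat M$ and preserve $\omega$. A conformal field $Y$ is determined by $\omega_{\hx}(Y)$, and
\begin{equation}\label{eq:bracket}
\omega([Y,Y'])=-[\omega(Y),\omega(Y')]+\kappa(Y,Y').
\end{equation}
The action of $\Conf(M,[g])$ on $\hat M$ is free and proper. Let $\exp(\hx,\zeta)$ be the time one flow of the vector field $\omega^{-1}(\zeta)$. If $\varphi$ is conformal and $\varphi(\hx)=\hy h$ with $h\in P$, then
\begin{equation}\label{eq:exp}
\varphi(\exp(\hx,\zeta))=\exp(\hy,\Ad(h)\zeta)\,h.
\end{equation}

\subsection{Essential groups and zeros of conformal vector fields}

\begin{known}[{\cite{Pe18} and \cite[Cor.~1.2, Thm.~3, Prop.~1.9]{Pe23}}]\label{k:structure}
Let $(M,g)$ be closed and smooth, with no conformally flat open subset, and assume that $G$ is essential. Then the Levi factor of $G$ is compact, and the nilradical $\Nil(G)$ is abelian and essential. If $\fr n$ is the Lie algebra of $\Nil(G)$, the radical of $\fr g$ is $\fr a\ltimes\fr n$, where $\fr a$ is abelian and acts faithfully and semi-simply on $\fr n$. The real parts of the weights of $\fr a$ belong to $\{0,\lambda\}$ for some $\lambda\in\fr a^*$.
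\end{known}

\begin{known}[{\cite[Thm.~1.2, \S5.3]{FM13}; see also \cite[Props.~4.5, 4.7]{Pe23}}]\label{k:linear}
Assume that no open subset of $M$ is conformally flat. Let $Y$ be a local conformal vector field vanishing at $x$. If $g$ is analytic, or if $\omega(Y)$ is nilpotent over $x$, then $\omega_{\hx}(Y)\in\oo_0$ for some $\hx\in\pi^{-1}(x)$. Hence $Y$ is linear in the chart $\zeta\in\oo_{-1}\mapsto\pi\exp(\hx,\zeta)$.
\end{known}

In particular, under the first assumption, a conformal field vanishing at $x$ is determined by its linear part at $x$.

A linear conformal field $Y$ with zero trace preserves the metric of $[g]$ whose volume is the coordinate volume. Any analytic tensor field invariant under $Y$ is invariant under the semi-simple and nilpotent parts of $Y$, as one sees on each term of its Taylor series. So, for $g$ analytic, these two parts are conformal, and they commute with all conformal fields that commute with $Y$.

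\subsection{Local automorphisms}

From here to the end of Section \ref{s:metric}, \emph{$(M,g)$ is closed, analytic and not conformally flat}. Conformal maps and fields are then analytic, and $W$ vanishes to finite order at every point. Let $\kappa^{(m)}$ be the $m$-th derivative of $\kappa$ along the fields $\omega^{-1}(\zeta)$, $\zeta\in\oo_{-1}$. By equivariance, all iterated derivatives of $\kappa$ along $\omega$-constant fields are linear combinations of components of the $\kappa^{(m)}$.

Given a conformal vector field $X$ on $M$, a \emph{local automorphism} is a local conformal map preserving $X$. We denote by $\z$ the sheaf of local conformal fields commuting with $X$.

\begin{known}[{\cite{Am,Gr,Mel,Pe16}; see \cite[\S3]{FM3}}]\label{k:frobenius}
Local conformal vector fields extend along paths. A vector tangent to $\hat M$ extends to a local conformal field if and only if it annihilates all the $\kappa^{(m)}$. Moreover, there are an algebraic $P$-module $V$ and an analytic equivariant map $\Phi:\hat M\to V$ such that $\Phi(\hx)=\Phi(\hy)$ if and only if a local automorphism sends $\hx$ to $\hy$.
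\end{known}

Two points are \emph{equivalent} if a local automorphism sends one to the other. The equivalence classes correspond to $P$-orbits in $V$. They are locally closed submanifolds, the boundary of a class consists of classes of smaller dimension, and their connected components are the $\z$-orbits. Consequently, a closed set on which a flow of local automorphisms is minimal lies in a single class.

The group $I_p$ of germs of local automorphisms fixing $p$ is an algebraic subgroup of $P$. It acts faithfully on $T_pM$, because the kernel of this action is unipotent and has zero Lie algebra. We say that $I_p$ is \emph{light-like} if it preserves $g_p$ and a pair $\pm\xi$ of light-like vectors.

\begin{lemma}\label{l:decomp}
Let $K$ be a compact subset of an equivalence class, and let $p\in K$. There is a compact family $\Theta$ of local automorphisms, defined on a common neighborhood of $p$, such that every germ of local automorphism sending $p$ into $K$ equals $\theta\circ i$ with $\theta\in\Theta$ and $i\in I_p$.

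If $I_p$ is light-like, we can take $i=\exp A$, where $A\in\z$ is zero or a null rotation about $\xi$. In this case, some continuous positive multiple of $g$ along $K$ is invariant under local automorphisms.
\end{lemma}

\begin{proof}
Fix $\hat p$ over $p$. Since $P\to P\Phi(\hat p)$ has local sections, a compact subset $\hat K$ of $\Phi^{-1}(\Phi(\hat p))$ projects onto $K$. For $\hat q\in\hat K$, the local automorphism sending $\hat p$ to $\hat q$ is $\exp(\hat p,\zeta)\mapsto\exp(\hat q,\zeta)$. By analyticity it is an automorphism on a neighborhood independent of $\hat q$. This gives $\Theta$. If $I_p$ is light-like, it is an algebraic subgroup of $\{\pm1\}\times(O(n-2)\ltimes\R^{n-2})$. Its intersection with $\R^{n-2}$ is a cocompact vector subgroup, and we enlarge $\Theta$ accordingly. Finally, all frames of $\Phi^{-1}(\Phi(\hat p))$ over a given point then define the same metric.
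\end{proof}

\section{Collapsing sequences}\label{s:collapse}

\begin{definition}
Let $U\subset M$ be open and non-empty. A sequence of conformal embeddings $\varphi_k:U\to M$, with $\varphi_k^*g=\lambda_k^2g$, \emph{collapses} if the differentials $d\varphi_k$ are uniformly bounded and $\lambda_k\to0$ pointwise.
\end{definition}

\begin{proposition}\label{p:collapse}
Let $(\varphi_k)$ be a collapsing sequence on $U$.
\begin{enumerate}
\item For $x\in U$, every limit value $L$ of $d_x\varphi_k$ has rank one, and $\ker L$ is invariant under all germs of conformal maps fixing $x$.
\item The $\varphi_k$ cannot all be restrictions of elements of $\Conf(M,[g])$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: holonomy.} This step only uses the bound on $d\varphi_k$. Let $\mathsf S$ be the Schouten tensor. Along a light-like geodesic $\gamma$ of $g$, the function $w_k=1/\lambda_k$ satisfies
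\[
w_k''=(\varphi_k^*\mathsf S-\mathsf S)(\dot\gamma,\dot\gamma)\,w_k .
\]
So $r=w_k'/w_k$ satisfies $r'\leq C-r^2$. As $r$ does not blow up on a fixed interval around $x$, it is bounded at $x$ independently of $k$. Light-like vectors span $T_xM$, so $d_x\log\lambda_k$ is bounded.

Thus the $1$-jet of $\lambda_k(x)^{-2}\varphi_k^*g$ at $x$ is bounded, and $\varphi_k$ sends it to a constant multiple of the $1$-jet of $g$. Using the $KAK$ decomposition of $CO(1,n-1)$ and extracting a subsequence, we get
\begin{equation}\label{eq:hol}
\varphi_k(\hx_k)=\hy_kh_k,\qquad \hx_k\to\hx\in\pi^{-1}(x),\quad\hy_k\to\hy,
\end{equation}
where $h_k\in CO(1,n-1)$ acts on $\oo_{-1}$ as $a_k\diag(1,b_k,\dots,b_k,b_k^2)$, with $a_k$ bounded, $b_k\leq1$ and $a_kb_k=\lambda_k(x)$.

\emph{Step 2: curvature.} Let $D,H\in\oo_0$ act on $\oo_{-1}$ as the identity and as $\diag(0,1,\dots,1,2)$. The eigenvalues of $H$ are at most $-1$ on $\Lambda^2\oo_{-1}^*$ and at most $1$ on $\fr p$. So $h_k$ acts on the target of $\kappa^{(m)}$ with eigenvalues $a_k^{-i}b_k^{-j}$, where $-i\leq-2$ and $-j\leq0$ are the eigenvalues of $D$ and $H$. The sequence $h_k\kappa^{(m)}(\hx_k)=\kappa^{(m)}(\hy_k)$ is bounded. If $a_k\to0$ along a subsequence, all the $\kappa^{(m)}(\hx)$ vanish, which is excluded. So we may assume $a_k\to a>0$ and $b_k\to0$. Then $L$ has rank one, and every $\kappa^{(m)}(\hx)$ is annihilated by $H$.

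Let $\alpha,e^1,\dots,e^{n-2}$ be the first $n-1$ covectors of the frame $\hx$, so that $\ker\alpha=\ker L$. By the above, $n\geq4$ and the first non-zero jet of $W$ at $x$ has the form
\[
\alpha^{\otimes m}\otimes\sum q_{ab}\,(\alpha\wedge e^a)\otimes(\alpha\wedge e^b).
\]
This tensor determines $\ker\alpha$, which proves (1). Shrink $U$ so that $W$ does not vanish on it. The conformally invariant tensor $\cB_{abcd}=W_{aibj}W_c{}^i{}_d{}^j$ is then, at each point of $U$, a positive multiple of $\alpha^{\otimes4}$.

\emph{Step 3: a foliation.} Let $\fr s\subset\oo$ be the sum of the eigenspaces of $\ad H$ with positive eigenvalues. It has dimension $2n-3$. The derivatives of the $\kappa^{(m)}$ at $\hx$ along $H$ vanish. Those along $\fr s$ vanish too, since they lie in eigenspaces of $H$ with positive eigenvalues. By Theorem \ref{k:frobenius}, all elements of $\R H\oplus\fr s$ extend to conformal fields. In particular there is a local conformal flow $h^s$, equal to $\diag(1,e^{-s},\dots,e^{-s},e^{-2s})$ in the exponential chart. The fields coming from $\fr s$ are exactly the conformal fields $Y$ such that $h^s_*Y\to0$ as $s\to+\infty$. They form a Lie algebra $\fr m$, which we extend to the universal cover $\tilde M$.

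Let $Y\in\fr m$. Applying $h^s$, we see that $\cB(Y,\cdot,\cdot,\cdot)=0$ and that $\omega(Y)$ is nilpotent near $x$. By analyticity, both facts hold on $\tilde M$. By Theorem \ref{k:linear}, each isotropy algebra of $\fr m$ embeds into $\so(1,n-1)$ as an algebra of nilpotent matrices, so it has dimension at most $n-2$. Hence all orbits of $\fr m$ have dimension at least $n-1$.

Now let $\fr h\supset\fr m$ be the sheaf of all conformal fields $Y$ with $\cB(Y,\cdot,\cdot,\cdot)=0$. Its orbits have dimension at most $n-1$ in $U$, hence everywhere. They therefore form a non-singular foliation $\mathcal F$ of $M$, of codimension one, invariant under $\Conf(M,[g])$. The continuous transverse density $|\cB|^{1/4}$ is invariant under $\fr h$, hence under holonomy, and it is positive on $U$.

\emph{Step 4: proof of (2).} Assume that $\varphi_k\in\Conf(M,[g])$. The $\fr m$-orbit of $\hx$ has tangent bundle $\omega^{-1}(\fr s)$, and it projects onto the leaf $\mathcal F_x$. So each of its points $\hx'$ is reached from $\hx$ by finitely many exponentials of elements of $\fr s$. As $\Ad(h_k)\to0$ on $\fr s$, formula \eqref{eq:exp} shows that \eqref{eq:hol} holds at $\hx'$, with the same $h_k$ and the same limit $\hy$. As $\Ad(h_k)$ converges on $\oo_{-1}$, it also shows that $\varphi_k$ converges uniformly near $\pi(\hx')$ to a map of rank one. Hence $\varphi_k\to\pi(\hy)$ locally uniformly on $\mathcal F_x$. This leaf is not compact, since no leaf is contained in a small ball.

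Fix a subsequence and a flow box $U'\subset U$ on which $\varphi_k$ converges to a map $\varphi$ that is injective on a transversal. We can apply the preceding paragraph at any $x\in U'$, after a further extraction. So $\mathcal F_x$ is not compact, and $\varphi$ is constant on $\mathcal F_x\cap U'$, which is therefore a single plaque. Non-compact leaves have infinite volume. It follows that the saturation of $U'$ has infinite measure for the product of $|\cB|^{1/4}$ and the leafwise volume. But this measure has a continuous density on the compact manifold $M$, a contradiction.
\end{proof}

Until the end of Section \ref{ss:flowmetric}, $X$ is an unbounded conformal vector field with flow $\phi^t$. We put
\[
Z=\{g(X,X)=0\},\qquad Z_0=\{X=0\},\qquad Z^*=Z\setminus Z_0 .
\]

\begin{corollary}\label{c:basic}
\begin{enumerate}
\item We have $g(X,X)\geq0$ on $M$.
\item Near $p\in Z_0$, we have $X=N+R$ in linearizing coordinates, where $N$ is a null rotation, $R$ generates a relatively compact linear group and $[N,R]=0$.
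\item If $p\in Z_0$, or if $p$ belongs to a compact minimal set $K\subset Z^*$ of $\phi^t$, then $I_p$ is light-like.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Suppose $X$ time-like on a closed ball. The map $d_x\phi^t$ sends the causal diamond with vertices $0$ and $X_x$ to the one with vertices $0$ and $X_{\phi^tx}$. So $d\phi^t$ is uniformly bounded on the ball. If the conformal factor of $\phi^k$ did not tend to $0$ at an interior point, Step 1 would give \eqref{eq:hol} with $h_k$ bounded, contradicting properness. So $(\phi^k)$ collapses, which is excluded.

(2) The real parts of the eigenvalues of the linear field $X$ are $c+\mu,c,\dots,c,c-\mu$, with $\mu\geq0$, and $X$ is semi-simple if $\mu>0$. If $c\neq0$ and $|c|\geq\mu$, then $(\phi^k)$ or $(\phi^{-k})$ collapses. If $|c|<\mu$, then $X$ is time-like somewhere on the plane spanned by its two light-like eigendirections. So $c=\mu=0$. The nilpotent part $N$ is non-zero because $X$ is unbounded.

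(3) If $p\in Z_0$, the differential of an element of $I_p$ commutes with $N$. So it is a positive multiple of an isometry preserving a pair $\pm\xi$, where $\xi$ spans the image of $N^2$. If the factor is not $1$, this element or its inverse is a contraction, contradicting Proposition \ref{p:collapse}(1).

Let $p\in K$. Then $I_p$ fixes $X_p$. If it does not preserve $g_p$, then, being algebraic, it contains a flow $h^s=\diag(1,e^{-s},\dots,e^{-s},e^{-2s})$, with $X_p$ as first basis vector. By Proposition \ref{p:collapse}(1), $I_p$ preserves the contracted hyperplane. So $I_p$ is the product of $\{h^s\}$ and a compact group. By Lemma \ref{l:decomp}, $\phi^k=\theta_k\circ h^{s_k}$ near $p$, with $\theta_k$ in a compact family, and $|s_k|\to\infty$ by properness. By analytic continuation, a subsequence of $(\phi^k)$ or of $(\phi^{-k})$ collapses on a fixed open set. This is excluded.
\end{proof}

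\section{Horizons of null rotations}\label{s:horizon}

\subsection{Leading norms}

Let $\xi$ be a light-like vector field along a set $\Omega$. Consider frames $(e_+,e_1,\dots,e_{n-2},\xi)$ with $g(e_+,\xi)=1$ and $(e_a)$ orthonormal in $\xi^\perp$. The \emph{weight} of a component of a covariant tensor $T$ is the number of its arguments equal to $e_+$ minus the number of those equal to $\xi$. Let $\beta$ be the least weight of a component which is not identically zero on $\Omega$. The \emph{leading norm} $F(T,\xi,g):\Omega\to\R_{\geq0}$ is the sum of the squares of the components of weight $\beta$. It does not depend on the frame, because a change of frame acts on these components orthogonally, up to components of lower weight.

\subsection{The horizon and its screen}\label{ss:screen}

Let $N$ be a null rotation at $p$. By Theorem \ref{k:linear}, there are analytic coordinates $(u,y,v,z)$ on a ball centered at $p$, with $z\in\R^{n-3}$, such that
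\[
N=y\partial_v-u\partial_y,\qquad g_p=2\,du\,dv+dy^2+|dz|^2 .
\]
We choose $g$ to be $N$-invariant. Give weight $1$ to $u$ and $du$, weight $-1$ to $v$ and $dv$, and weight $0$ to the other coordinates and their differentials. Then $N$ is the raising operator of a copy of $\fr{sl}_2(\R)$ acting linearly. Therefore:
\begin{equation}\label{eq:weights}
\text{\emph{all Taylor monomials of an $N$-invariant tensor field have weight $\geq0$.}}
\end{equation}
For $g$, this says that $u^2$ divides $g_{vv}$, that $u$ divides $g_{vy}$ and the $g_{vz_i}$, and that the restriction of $g$ to $\cH=\{u=0\}$ does not depend on $v$. So $\cH$ is a light-like hypersurface with kernel $\partial_v$, and $g(N,N)=\sigma^2$ for an analytic defining function $\sigma$ of $\cH$.

We call $\cH$ the \emph{horizon} of $N$. Its quotient by $\partial_v$ is the \emph{screen}; it has coordinates $(y,z)$ and a Riemannian metric $\bar g$. A vector field is \emph{vertical} along a light-like hypersurface if it is tangent to its kernel. A conformal field $Y$ commuting with $N$ is tangent to $\cH$, and projects to a conformal field $\bar Y$ of the screen.

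\begin{lemma}\label{l:screen}
Near any of its zeros, $\bar Y$ generates a relatively compact group. In particular, its linear part $D\bar Y$ at a zero is skew-symmetric, its zero set is a submanifold with tangent space $\ker D\bar Y$, and $\bar Y=0$ if $D\bar Y$ vanishes at some zero.
\end{lemma}

\begin{proof}
Write $W=\sigma^mT$ with $T$ not identically zero on $\cH$. Let $F=F(T,\nabla\sigma,g)$, a non-zero analytic function on $\cH$. It is $N$-invariant, so it descends to the screen. Replacing $g$ by $\varrho^2g$ replaces $\sigma$ by $\varrho\sigma$ and $F$ by $\varrho^{-2(m+w_0)}F$. So $\bar Y$ preserves $F^{1/(m+w_0)}\bar g$, and hence a locally finite measure with full support and no atom. Therefore no open set is attracted to a zero of $\bar Y$, in positive or in negative time.

In dimension $1$, it follows that $\bar Y=0$ as soon as it has a zero. In dimension $2$, the field $\bar Y$ is holomorphic, so it vanishes identically or is conjugate to a rotation. In dimension at least $3$, we use \cite[Thm.~1.2]{Fr12a}: near a zero, a Riemannian conformal field generates a relatively compact group or is conjugate to an essential M\"obius field. In the second case an open set would be attracted to the zero.
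\end{proof}

\begin{lemma}\label{l:vertical}
Assume moreover that $Y_p$ is a non-zero multiple of $\partial_v$. Let $\cH^0\subset\cH$ be the preimage of the component of $\{\bar Y=0\}$ through the origin. There is a conformal field $Y'$ near $p$ which is vertical along $\cH$, equals $Y$ on $\cH^0$, and commutes with every conformal field that commutes with $Y$ and $N$.
\end{lemma}

\begin{proof}
The field $Y$ is tangent to the zero set $\{u=y=0\}$ of $N$. So the skew-symmetric map $D\bar Y$ annihilates $\partial_y$ at the origin, and $\cH^0$ contains a point $p'$ with $y\neq0$. Choose $c$ such that $Y-cN$ vanishes at $p'$. Its linear part annihilates the light-like vector $N_{p'}$ and is skew-symmetric on the screen. So it belongs to $\so(n-2)\ltimes\R^{n-2}$.

Let $Y-cN=R+N'$ be the Jordan decomposition in linearizing coordinates at $p'$. Both terms are conformal, have the required commutation property, and extend to the ball. The nilpotent part $N'$ satisfies $D\bar N'=0$ at $p'$, so $\bar N'=0$. Thus $Y'=Y-R=cN+N'$ is vertical. The zero set of $R|_\cH$ is contained in $\cH^0$ near $p'$. As $R$ generates a relatively compact group, this zero set is a submanifold of dimension $1+\dim\ker D\bar Y=\dim\cH^0$. So $R$ vanishes on an open subset of $\cH^0$, hence on $\cH^0$.
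\end{proof}

\subsection{Two vector fields with a common horizon}

\begin{lemma}\label{l:two}
Let $Y_1,Y_2$ be commuting conformal fields near a point $q$, both vertical along an analytic light-like hypersurface $\cH\ni q$. Assume that $Y_1(q)\neq0$ and that $Y_2=fY_1$ on $\cH$, with $d_qf\neq0$. There is a metric $g_1\in[g]$ near $q$, invariant under $Y_1$ and $Y_2$, with the following properties.
\begin{enumerate}
\item The planes $(\ker df)^\perp$ are tangent to a foliation of $\cH$, whose holonomy preserves the transverse metric induced by $g_1$ on $\ker df/\R Y_1$.
\item On the leaf $\Lambda$ through $q$, we have $|df|_{g_1}=Q(f)$ for a polynomial $Q$ of degree at most $2$.
\item Let $T$ be an analytic covariant tensor field near $q$, invariant under $Y_1$ and $Y_2$. Its leading norm $F(T,Y_1,g_1)$ on $\Lambda$ is a function of $f$ which extends analytically to the component $J$ of $\{Q>0\}$ containing $f(q)$.
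\end{enumerate}
\end{lemma}

\begin{proof}
At $q'\in\cH$, the field $Y_2-f(q')Y_1$ vanishes, and its linear part restricts to $df\otimes Y_1$ on $T\cH$. As $df(Y_1)=0$, it is a null rotation, whose linear part has image $(\ker df)^\perp\subset T\cH$. So the projection of $Y_2$ to the local orbit space of $Y_1$ is the product of a defining function of $\cH$ and a non-vanishing field tangent to $\cH$. Straightening it, we get coordinates $(u,y,v,z)$ centered at $q$ in which $\cH=\{u=0\}$, $Y_1=\partial_v$ and $Y_2=\tilde f(u,y,z)\partial_v-u\partial_y$. Add to $v$ a solution $\chi(u,y,z)$ of $u\partial_y\chi=\tilde f-\tilde f|_{u=0}$. Then
\[
Y_1=\partial_v,\qquad Y_2=f(y,z)\,\partial_v-u\,\partial_y,\qquad(\ker df)^\perp=\langle\partial_y,\partial_v\rangle .
\]
Both fields preserve the coordinate volume. Let $g_1$ be the corresponding metric. The gradients $\nabla z_i$ are invariant under both fields, and along $\cH$ they give a basis of $\ker df/\R Y_1$. Their scalar products are invariant functions, hence independent of $y$ and $v$. This proves (1).

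We now work on the invariant $3$-manifold $\{z=0\}$. We write $g_{ab}$ for the components of $g_1$, and a prime for $\partial_y$. Invariance under $Y_2$ gives
\begin{gather*}
ug_{vv}'=0,\qquad ug_{vy}'=f'g_{vv},\qquad ug_{yy}'=2f'g_{vy},\\
ug_{uv}'=-g_{vy},\qquad ug_{uy}'=f'g_{uv}-g_{yy}.
\end{gather*}
Let $a$ and $b$ be the restrictions of $g_{uv}$ and $g_{yy}$ to $\Lambda=\{u=z=0\}$. The equations show that $a''/f'$ is constant, that $b'=-2f'a'$ and that $b=f'a$. The first two facts say that $b$ is a polynomial in $f$ of degree at most $2$. The last two give $a=cb^{-1/2}$ for a constant $c\neq0$, and $dy/df=cb^{-3/2}$. Finally $|df|_{g_1}=|f'|b^{-1/2}=b/|c|$, which proves (2).

Let $\mathcal R$ be the ring of germs of functions of $f$ which extend analytically to $J$. It contains $a^{-1}$, $b^{-1/2}$ and $dy/df$, and it is stable under integration. For an invariant covariant tensor $T$ on $\{z=0\}$, with components $T_I$, invariance reads
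\[
u\,T_I'=-\sum T_{I_1}+f'\sum T_{I_2}.
\]
Here $I_1$ is obtained from $I$ by changing one index $u$ into $y$, and $I_2$ by changing one index $y$ into $v$. For the coefficients of the expansion $T_I=\sum T_{I,k}u^k$, we get
\[
\frac{dT_{I,k}}{df}=-\frac{dy}{df}\sum T_{I_1,k+1}+\sum T_{I_2,k+1}.
\]
Since $I_1$ and $I_2$ have lower weight than $I$, induction on the weight shows that all the $T_{I,k}$ belong to $\mathcal R$.

Now let $T$ be as in (3). Orthonormalizing the $\nabla z_i$ gives invariant fields $Z_i$. We apply what precedes to the tensors obtained by inserting some of the $Z_i$ into $T$ and restricting to $\{z=0\}$. It follows that along $\Lambda$, all components of $T$ in the frame $(a^{-1}\partial_u,b^{-1/2}\partial_y,Z_i,\partial_v)$ belong to $\mathcal R$. This proves (3).
\end{proof}

\section{Light-like orbits of an unbounded flow}\label{s:core}

Theorem \ref{thm:flow}(2) says that the analytic set
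\[
B=\{p\in M:\ g_p(X,Y)=0\text{ for all }Y\in\z\}\subset Z
\]
is empty. We prove this by contradiction, after two subsections on the geometry of $Z$.

\subsection{Points with null rotations in their isotropy}

For $p\in Z^*$, let $\uu_p\subset\z$ consist of $0$ and the null rotations at $p$. These are necessarily about $X_p$. The space $\uu_p$ is abelian, because the linear parts commute. It is defined by the linear equations
\begin{equation}\label{eq:u}
A(p)=0,\qquad\operatorname{div}A(p)=0,\qquad(X^\flat\wedge dA^\flat)_p=0 .
\end{equation}
Let $E_p\subset X_p^\perp$ be the sum of the images of the linear parts of the elements of $\uu_p$.

\begin{lemma}\label{l:axis}
Let $p\in Z^*$, and let $\cH$ be the horizon of a non-zero element of $\uu_p$. Near $p$, the set $\cH^0=\cH\cap Z$ is a submanifold, and the following hold.
\begin{enumerate}
\item There is $X'\in\z$, vertical along $\cH$, equal to $X$ on $\cH^0$, and commuting with $\uu_p$. Every $A\in\uu_p$ satisfies $A=f_AX'$ on $\cH$ for some function $f_A$.
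\item For $q\in\cH^0$, the map $A\mapsto A-f_A(q)X'$ embeds $\uu_p$ into $\uu_q$. If $A\neq0$, then $d_qf_A\neq0$, and the plane $(\ker d_qf_A)^\perp\subset E_q$ is tangent to $\cH^0$.
\item For $w\in T\cH^0$, the form $\iota_wdX^\flat$ is a multiple of $X^\flat$. If $p\in B$, then $\cH^0\subset B$.
\item A submanifold $S\subset Z$ through $p$ with $TS\subset X^\perp$ is contained in $\cH^0$ near $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\cH$ we have $g(X,X)=\bar g(\bar X,\bar X)$. So $\cH^0$ is the submanifold of Lemma \ref{l:vertical}, which also provides $X'$. For $A\in\uu_p$ we have $D\bar A=0$, so $\bar A=0$ by Lemma \ref{l:screen}. This proves (1).

The field $A-f_A(q)X'$ vanishes at $q$, with linear part $d_qf_A\otimes X$ on $T_q\cH$. So it belongs to $\uu_q$. It is non-zero if $A\neq0$, because $X'(p)\neq0$. The function $f_A$ is $X$-invariant and $D\bar X$ is skew-symmetric, so the gradient of $f_A$ on the screen lies in $\ker D\bar X$. This proves (2).

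The restriction of $X^\flat$ to $\cH$ is $\bar g(\bar X,\cdot)$. At a zero of $\bar X$, its exterior derivative is $2\bar g(D\bar X\,\cdot,\cdot)$. So $\iota_wdX^\flat$ vanishes on $T\cH=X^\perp$, and equals $c(w)X^\flat$. For $Y\in\z$, the form $\mathcal L_YX^\flat$ is a multiple of $X^\flat$. Cartan's formula then gives $w\cdot g(X,Y)=c(w)\,g(X,Y)$, and this linear equation proves (3).

On $\cH=\{u=0\}$ we have $X^\flat=a\,du+O(\sqrt{g(X,X)})$, with $a\neq0$. Since $g(X,X)$ is smooth and non-negative, its square root is Lipschitz. Comparing a point of $Z$ with its projection to $\cH$, we get $X^\flat=a\,du+O(|u|)$ on $Z$. Hence $|du|\leq C|u|$ on $S$, and (4) follows from Gronwall's lemma.
\end{proof}

\begin{lemma}\label{l:minimal}
Let $K\subset Z^*$ be a compact minimal set of $\phi^t$, and let $p\in K$. There are local automorphisms $\theta_t$ in a compact family, and elements $A_t\in\uu_p$, such that $|A_t|\to\infty$ as $|t|\to\infty$, $|A_{t'}-A_t|$ is bounded for $|t'-t|\leq1$, and
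\begin{equation}\label{eq:return}
\phi^{\,t-f_{A_t}(q)}(q)=\theta_t(q)
\end{equation}
for all $t\in\R$ and all $q$ in a fixed neighborhood of $p$ in $\cH^0$.
\end{lemma}

\begin{proof}
By Corollary \ref{c:basic}(3) and Lemma \ref{l:decomp}, $\phi^t=\theta_t\circ\exp A_t$ as germs at $p$. Properness gives $|A_t|\to\infty$; in particular $\uu_p\neq0$. The bound follows from $\exp(A_{t'}-A_t)=\theta_{t'}^{-1}\phi^{t'-t}\theta_t$. On $\cH^0$ we have $A_t=f_{A_t}X$, with $f_{A_t}$ constant along $X$. This gives \eqref{eq:return} near $p$, and then on a fixed connected neighborhood by analyticity.
\end{proof}

\subsection{Neighborhood of the zeros}

Near $p\in Z_0$, write $X=N+R$ as in Corollary \ref{c:basic}. We choose the coordinates of Section \ref{ss:screen} so that $R$ acts linearly on $z$ only. The non-negative function $g(X,X)$ vanishes on $\{u=0,\ Rz=0\}$, and its quadratic part is $u^2+|Rz|^2$. So, near $p$,
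\[
Z=\{u=0,\ Rz=0\},\qquad X|_Z=y\partial_v,\qquad Z_0=Z\cap\{y=0\}.
\]
Thus $Z$ is a light-like submanifold in a neighborhood of $Z_0$. Let $\cN$ be the one-dimensional foliation defined by its kernel. The compact hypersurface $Z_0\subset Z$ is saturated by $\cN$.

\begin{lemma}\label{l:zeros}
\begin{enumerate}
\item Near each point of $Z_0$ there is a non-vanishing $Y'\in\z$ which is vertical along the horizon of $N$.
\item On some saturated neighborhood of $Z_0$ in $Z$, the holonomy maps of $\cN$ are uniformly bounded in the $C^2$ norm. Along each leaf of this neighborhood, the distance to $Z_0$ varies by a uniformly bounded factor.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K\subset Z_0$ be a minimal set of $\cN$, and let $p\in K$. Choose $\hat p$ with $\omega_{\hat p}(N)\in\oo_0$, and let $\zeta\in\oo_{-1}$ correspond to $\partial_v$. We claim that the maximal curve $v\mapsto\pi\exp(\hat p,v\zeta)$, $v\in(v_-,v_+)$, covers the whole leaf of $p$. This leaf is a light-like geodesic, so it develops into a light-like line of the Einstein universe. The parameter $v$ is an affine coordinate on this line, and omits one point. Along a curve of zeros of $N$, the element $\omega(N)$ is transported as in the flat model. At the omitted point, the model null rotation has zero linear part. By Theorem \ref{k:linear} the development avoids this point, and the claim follows.

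The map $\Phi\circ\exp(\hat p,\cdot):\oo_{-1}\to V$ is $N$-equivariant, and the weights of $V$ are bounded. The argument of \eqref{eq:weights} shows that $c(v)=\Phi(\exp(\hat p,v\zeta))$ is a polynomial.

Suppose that each $P$-orbit contains $c(v)$ for only finitely many $v\in(v_-,v_+)$. Then the semi-algebraic sets $Pc(I)$, for $I$ an open subinterval, all have the same dimension. Let $C_t=Pc((t,v_+))$. Every half-leaf is dense in $K$, so the closure of $C_t$ contains the whole curve. As $\dim(\overline{C_t}\setminus C_t)<\dim C_t$, we get $c(v)\in C_t$ for all but finitely many $v$. Taking a sequence $t\to v_+$, we find an orbit which is met infinitely often, a contradiction. So some $P$-orbit contains $c(v)$ for an infinite semi-algebraic set of parameters, hence for an interval.

Moving $p$ along its leaf, we therefore find $Y\in\z$ with $Y_p=\partial_v$. It commutes with $N$, so Lemma \ref{l:vertical} gives a vertical field $Y'\in\z$ with $Y'_p\neq0$. A vertical field commuting with $y\partial_v$ has a coefficient independent of $v$ on the horizon. So the continuation of $Y'$ along the leaf never vanishes, and this leaf lies in the equivalence class $O$ of $p$. The same holds at every point of $O$. As $O$ is locally closed and $K\subset\overline O$, the set $K\setminus O$ is closed and saturated. Hence $K\subset O$. Every leaf of $Z_0$ accumulates on a minimal set, so continuation of $Y'$ along leaves proves (1).

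Let $\gamma$ be a path from $p$ in its leaf. Composing flows of the fields $Y'$, we get a germ of local automorphism which induces the holonomy of $\cN$ along $\gamma$. By Corollary \ref{c:basic}(3) and Lemma \ref{l:decomp}, it equals $\theta_\gamma\circ\exp A$, with $\theta_\gamma$ in a compact family. By Lemma \ref{l:screen}, $\bar A=0$. So $\theta_\gamma$ induces the germ of holonomy along $\gamma$.

Fix a small connected analytic transversal $\tau$ at $p$. If $\gamma'$ extends $\gamma$ by a short arc, then $\theta_\gamma|_\tau$ and $\theta_{\gamma'}|_\tau$ take values in a common flow box. By analyticity, they have the same projection to its space of plaques. It follows step by step that the holonomy along every $\gamma$ is defined on all of $\tau$ and is given by $\theta_\gamma$. The maps $\theta_\gamma$ preserve $Z_0$, so the bounds of (2) hold on the saturation of $\tau$. Finitely many such saturations cover $Z_0$.
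\end{proof}

In particular, \emph{every orbit of $\phi^t$ in $Z^*$ has compact closure in $Z^*$}. Moreover $Z\subset B$ near $Z_0$, because the fields of $\z$ are tangent to $Z$. So if $B$ is non-empty, then so is $B^*=B\setminus Z_0$. \emph{We assume this until the end of Section \ref{s:core}.}

\subsection{A closed light-like submanifold}

\begin{lemma}\label{l:S}
There is a connected $\z$-invariant submanifold $S\subset B^*$, closed in $M\setminus Z_0$, such that $0\neq E_p\subset T_pS\subset X_p^\perp$ for all $p\in S$.
\end{lemma}

\begin{proof}
The set $B^*$ contains a compact minimal set of $\phi^t$. By Lemma \ref{l:minimal}, the maximum of $\dim\uu_p$ over $B^*$ is positive. By \eqref{eq:u}, the set $\cP\subset B^*$ where it is attained is semi-analytic and closed in $M\setminus Z_0$.

Call a local analytic vector field on $M\setminus Z_0$ \emph{admissible} if it belongs to $\z$, or if its values along $\cP$ lie in $E$. The system \eqref{eq:u} has constant rank on $\cP$, so by Cramer's rule the fields of the second kind span $E_p$ for $p\in\cP$. By Lemma \ref{l:axis}(2),(3), the submanifold $\cH^0$ through $p\in\cP$ is contained in $\cP$, and $E$ is tangent to it. So admissible flows preserve $\cP$.

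Among the non-empty, closed, semi-analytic subsets of $\cP$ invariant under admissible flows, choose a connected one $S$ of least dimension. The points near which $S$ is not an analytic submanifold of this dimension form a closed invariant semi-analytic set of smaller dimension \cite[\S7]{BM}. So $S$ is a submanifold.

Admissible flows preserve the $1$-form $X^\flat|_{TS}$ up to a factor. For fields of the second kind, this follows from Cartan's formula and Lemma \ref{l:axis}(3). By minimality, this form vanishes either identically or nowhere. In the first case we are done.

In the second case, let $p\in S$ and $A\in\uu_p$. Choose a curve $p(t)$ in $S$ with $p(0)=p$ and initial velocity $w\notin X^\perp$, and a smooth family $A(t)\in\uu_{p(t)}$ with $A(0)=A$. Differentiating $A(t)(p(t))=0$ gives $\nabla_wA=-\dot A(0)(p)\in\z(p)$. The vectors $\nabla_wA$ and $X_p$ span $E_p$, so $E_p\subset\z(p)\subset X_p^\perp$. We then replace $S$ by one of its $\z$-orbits of least dimension, which is closed in $M\setminus Z_0$.
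\end{proof}

\subsection{The asymptotic shear}

Let $\eta$ be a smooth $1$-form on $S$ with $\eta(X)=1$. The forms
\[
n_t=\phi^{t*}\eta-\eta=\int_0^t\phi^{r*}(\mathcal L_X\eta)\,dr
\]
vanish on $X$, and satisfy $n_{t+r}=n_t+\phi^{t*}n_r$.

\begin{proposition}\label{p:shear}
As $t\to+\infty$, $n_t/t$ converges locally uniformly to a smooth, closed, nowhere vanishing $1$-form $\nu$ on $S$, invariant under $\phi^t$. Near each point of $S$ there are $\cH,Y_1,Y_2,f$ as in Lemma \ref{l:two}, with $S\subset\cH$ and $f>0$, such that along $S$
\[
Y_1=X,\qquad(\ker df)^\perp\subset TS,\qquad\nu=-d\log f .
\]
\end{proposition}

\begin{proof}
Let $K\subset S$ be a compact minimal set and let $p\in K$. By Lemma \ref{l:axis}(4), identity \eqref{eq:return} holds on a neighborhood $O_p$ of $p$ in $S$. Put $\tau(t,q)=t-f_{A_t}(q)$. Since $f_A(p)=0$, we can shrink $O_p$ so that $\tau(t+1,q)-\tau(t,q)\in[\frac12,\frac32]$. Every real number is then within distance $2$ of some $\tau(t,q)$. Differentiating \eqref{eq:return} gives
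\[
d_q\phi^\tau=d_q\theta_t+d_qf_{A_t}\otimes X\qquad\text{on }T_qS,\quad\tau=\tau(t,q).
\]
So the flow is uniformly bounded on $TS/\R X$ over $O_p$, and
\begin{equation}\label{eq:shear}
n_{\tau(t,q)}(q)=d_qf_{A_t}+O(1),\qquad q\in O_p .
\end{equation}
Since $E\subset TS$, the linear map $A\mapsto d_qf_A|_{TS}$ is injective.

By Lemma \ref{l:decomp}, the flow preserves a continuous Euclidean metric on $TS/\R X$ over $K$. Apply Birkhoff's theorem to the components of $\mathcal L_X\eta$, on the compact bundle of orthonormal frames. We get a point $p\in K$ at which $n_t/t$ converges. For this point, \eqref{eq:shear} shows first that $A_t/t$ converges to some $A\in\uu_p$, and then that
\[
n_t/t\longrightarrow df_A/(1-f_A)\quad\text{uniformly on }O_p .
\]
Every orbit in $S$ accumulates on a compact minimal set, so the translates of such sets $O_p$ by the flow cover $S$. Hence the limit $\nu$ exists on $S$, and it is smooth, closed and invariant. On $O_p$, it vanishes identically if $A=0$. Otherwise it vanishes nowhere, and it has the announced form with $Y_1=X'$ and $Y_2=X'-A$. As $S$ is connected, it remains to exclude $\nu\equiv0$.

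Suppose $\nu\equiv0$, and fix $K$. Then $\sup_K|n_r|=o(|r|)$ as $|r|\to\infty$. For any $p\in K$, the cocycle relation and \eqref{eq:shear} give
\[
n_t=df_{A_t}+o(|A_t|)\quad\text{uniformly on }O_p\cap K .
\]
Recall that $|A_t|\to\infty$. Cover the connected set $K$ by finitely many $O_p$. We see that for large $t$, the norm $|n_t|$ is everywhere on $K$ comparable to $c_t=\max_K|n_t|$. We also see that a subsequence of $n_t/c_t$ converges uniformly on $K$ to a continuous, nowhere vanishing form $\nu_0$. This form is invariant, because $\phi^{r*}n_t-n_t=\phi^{t*}n_r-n_r$ is bounded for fixed $r$. So $\langle n_t,\nu_0\rangle$, computed with the invariant metric, is a real additive cocycle over $K$. It is positive everywhere on $K$ for some $t>0$, so it grows linearly. This is a contradiction.
\end{proof}

\subsection{Renormalization}

Let $\cE$ be the vector field on $S$ which is orthogonal to $\ker\nu$ and satisfies $\nu(\cE)=1$ and $\eta(\cE)=0$. Let $\psi^s$ be its local flow. Modulo $X$, the field $\cE$ is $\phi^t$-invariant and does not depend on the form $\eta$ used to normalize it. Hence
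\begin{equation}\label{eq:aff}
[\cE,X]=bX,\qquad b=(\mathcal L_X\eta)(\cE).
\end{equation}
So $\psi^s$ sends orbits of $X$ to orbits of $X$, and changing $\eta$ only slides points along these orbits.

\begin{lemma}\label{l:trap}
There is a compact set $C\subset S$, invariant under $\phi^t$ for all $t$ and under $\psi^s$ for $s\geq0$, whose interior contains a compact minimal set of $\phi^t$.
\end{lemma}

\begin{proof}
If $S$ is compact, take $C=S$. Otherwise $S$ accumulates on $Z_0$. Let $\delta$ be the Riemannian norm of $X$. On each side of $Z_0$ in $Z$, it is a smooth defining function of $Z_0$, and $X=\delta\xi$ with $\xi$ tangent to $\cN$. Take $\eta=\eta_0/\delta$, where $\eta_0$ is the Riemannian dual of $\xi$. Since $\xi\cdot\delta=O(\delta)$, we have
\[
\mathcal L_X\eta=\iota_\xi d\eta_0-\frac{\xi\cdot\delta}{\delta}\,\eta_0+\frac{d\delta}{\delta}=\frac{d\delta}{\delta}+O(1).
\]
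This form vanishes on $\xi$, so the flow acts on it through the holonomy of $\cN$. By Lemma \ref{l:zeros}(2), the same estimate holds for $\phi^{t*}(\mathcal L_X\eta)$, uniformly in $t$. Hence $\nu=d\delta/\delta+O(1)$.

Let $q\in S$ be close to $Z_0$, and let $Y'$ be given by Lemma \ref{l:zeros}(1). For a small constant $c$, the field $N-cY'$ belongs to $\uu_q$. So $E_q\subset T_qS$ contains a vector close to $\partial_y$, and $\delta|\nu|$ is bounded below. Therefore $|\cE|=O(\delta)$, and $\cE\cdot\log\delta=1+O(\delta)$.

For small $\epsilon$, the compact set $S\cap\{\delta\geq\epsilon\}$ is thus forward invariant under $\psi^s$, and contains a given compact minimal set in its interior. Let $C$ be the closure of its saturation by $\phi^t$. It avoids $Z_0$ by Lemma \ref{l:zeros}(2).
\end{proof}

We now replace $\eta$ by $\frac1{t_1}\int_0^{t_1}\phi^{t*}\eta\,dt$, whose Lie derivative along $X$ is $n_{t_1}/t_1$. For $t_1$ large, Proposition \ref{p:shear} gives $b\geq\frac12$ on $C$. By \eqref{eq:aff},
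\begin{equation}\label{eq:contract}
d_q\psi^s(X)=\exp\Big(-\int_0^sb(\psi^rq)\,dr\Big)X,
\end{equation}
and the factor is at most $e^{-s/2}$ for $q\in C$ and $s\geq0$. The next proposition says that nothing compensates for this contraction.

\begin{proposition}\label{p:subexp}
For every $\epsilon>0$, we have $\|d\psi^s\|=O(e^{\epsilon s})$ as $s\to+\infty$, uniformly on $C$.
\end{proposition}

\begin{proof}
The flow $\psi^s$ preserves $\nu$ and the flag $\R X\subset\ker\nu\subset TS$. It contracts $\R X$ and acts trivially on $TS/\ker\nu$. This settles the case $\dim S=2$. In general, $\cE$ is tangent to $(\ker df)^\perp$. So by Lemma \ref{l:two}(1), $\psi^s$ acts conformally on $\ker\nu/\R X$. Let $\rho(s,q)$ be its dilation factor there, for the metric $g$. By the triangular form of $d\psi^s$ and the compactness of $C$, it suffices to show that the cocycle $\log\rho$ has non-positive mean for every ergodic $\psi^s$-invariant probability measure on $C$.

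Suppose that the mean is positive for a measure $\mu$, with support $\Omega$. Let $m$ be the least order of vanishing of $W$ at points of $\Omega$, and let $T_g=\nabla^mW$. Along $\Omega$, this tensor does not depend on the connection. Let $F_g=F(T_g,X,g)$ be its leading norm on $\Omega$, and let $\beta$ be the corresponding weight. At each point, $T_g$ is invariant under a null rotation about $X$, so $\beta\geq0$ by \eqref{eq:weights}. If $g=\varrho^2g_1$, then
\begin{equation}\label{eq:scale}
F_g=\varrho^{-2w}F_{g_1},\qquad w=m+w_0+\beta>0 .
\end{equation}
The function $F_g$ is continuous and not identically zero on $\Omega$. So there is a $\psi^s$-recurrent point $q\in\Omega$ with $F_g(q)>0$ and $\rho(s):=\rho(s,q)\to\infty$.

Apply Lemma \ref{l:two} near each point of the orbit $\{\psi^sq\}_{s\geq0}$. Since $\nu=-d\log f$, we may multiply $Y_2$ by a constant so that $f=e^{-s}$ along the orbit. By Lemma \ref{l:two}(1), we may multiply $g_1$ by a constant so that $g=\rho(s)^2g_1$ along the orbit. Lemma \ref{l:two}(2) then reads
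\[
Q(e^{-s})=|df|_{g_1}=e^{-s}\rho(s)\,|\nu|_g(\psi^sq).
\]
The right-hand side is defined along the whole orbit, so the local polynomials $Q$ all coincide, and $Q>0$ on $(0,1]$. As $|\nu|_g$ is bounded below on $C$, we have $Q(f)/f\to+\infty$ when $f\to0^+$. Hence $Q(0)>0$.

The tensor $T_{g_1}$ is invariant under $Y_1$ and $Y_2$. By Lemma \ref{l:two}(3), the function $e^{-s}\mapsto F_{g_1}(\psi^sq)$ is analytic on $(0,1]$ and extends analytically across $0$. So it is bounded, and \eqref{eq:scale} gives $F_g(\psi^sq)\to0$. This contradicts the choice of $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}(1) and (2)]
Point (1) is Corollary \ref{c:basic}(1). For (2), we complete the contradiction. As $X$ does not vanish on $C$, there is $t_0\in(0,1)$ such that $\phi^{t_0}$ has no fixed point in $C$. Let $p$ belong to a compact minimal set in the interior of $C$, and let $L$ be a large integer. By the pigeonhole principle, two of the points $p,\phi^1p,\dots,\phi^Lp$ are joined by a path in $C$ of length $O(L^{-1/n})$. They are also joined by an orbit segment of $X$ of duration between $1$ and $L$.

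By \eqref{eq:contract}, there is $s\leq2\log(L/t_0)$ such that $\psi^s$ sends this segment to a segment of duration exactly $t_0$. By Proposition \ref{p:subexp}, the endpoints of the new segment are at distance $O(L^{2\epsilon-1/n})$. Take $\epsilon<1/(2n)$ and let $L\to\infty$. We obtain a fixed point of $\phi^{t_0}$ in $C$, a contradiction. So $B$ is empty.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: construction of an invariant metric}\label{s:metric}

\subsection{Case of a flow}\label{ss:flowmetric}

We prove Theorem \ref{thm:flow}(3). We now know that $X$ does not vanish. Let $\Sigma\subset Z$ be a compact $\z$-orbit, of dimension $d$. Its tangent spaces contain the light-like vector $X$ and a vector not orthogonal to it, so $\Sigma$ is Lorentzian. It contains a minimal set of $\phi^t$. By Corollary \ref{c:basic}(3), the frames in a fiber of $\Phi$ single out a smooth $\z$-invariant multiple of $g$ along $\Sigma$. Extend it to a metric of $[g]$ for which $\Sigma$ has zero mean curvature. This condition determines the normal derivatives of the conformal factor. So the $1$-jet of the extension along $\Sigma$ is $\z$-invariant.

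This $1$-jet and the orthonormal frames adapted to $T\Sigma\oplus T\Sigma^\perp$ form a subbundle $\hat\Sigma\subset\hat M|_\Sigma$, with group $O(1,d-1)\times O(n-d)$. The fields of $\z$ are tangent to it. For small $\epsilon$, consider the map
\[
(\hx,\zeta)\mapsto\exp(\hx,\zeta),\qquad\hx\in\hat\Sigma,\quad\zeta\in\R^{n-d}\subset\oo_{-1},\quad|\zeta|<\epsilon .
\]
It induces a diffeomorphism from the normal disc bundle onto a neighborhood of $\Sigma$. The frames $\exp(\hx,\zeta)$ are orthonormal for a metric $g/\varphi_\Sigma$ on this neighborhood. The fields of $\z$ extend along radial segments and commute with the exponential map. So they preserve both $g/\varphi_\Sigma$ and the function $|\zeta|^2$.

Let $\chi_\Sigma\geq0$ be a smooth function of $|\zeta|^2$, positive on $\Sigma$ and compactly supported in the neighborhood. The open set $\{\chi_\Sigma>0\}$ is $\z$-invariant. The closure of any $\z$-orbit in $Z$ contains a compact $\z$-orbit. So these open sets cover $Z$, and we extract a finite subcover. The function
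\[
\varphi=g(X,X)+\sum_i\chi_{\Sigma_i}\varphi_{\Sigma_i}
\]
is smooth and positive. Under $\phi^t$, each of its terms is multiplied by the same factor as $g$. Hence $g/\varphi$ is $\phi^t$-invariant. \qed

\subsection{Case of the identity component}

Suppose that $G$ is essential while $M$ is not conformally flat. By Theorem \ref{k:structure}, the closed subgroup $\Nil(G)$ is essential and isomorphic to $\R^r\times\mathbf T$, with $\mathbf T$ a torus. If $r\leq1$, then Theorem \ref{thm:flow}(3) and averaging over $\mathbf T$ give an invariant metric. So $r\geq2$.

Let $(X_i)$ be a basis of $\fr n$. As observed in \cite[Prop.~3.1]{Pe23}, the function $(\sum g(X_i,X_j)^2)^{1/2}$ must vanish at some point $x$, since otherwise dividing $g$ by it gives a $\Nil(G)$-invariant metric. Then $\fr n(x)$ is totally isotropic, so $\fr n_x$ has codimension at most $1$. It is therefore not contained in the Lie algebra of $\mathbf T$, and it contains an unbounded vector field. This field has a zero, contradicting Theorem \ref{thm:flow}(2). Theorem \ref{thm:main} is proved. \qed

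\section{Proof of Theorem \ref{thm:embedding}: embedding into $\so(2,n)$}\label{s:embedding}

In this section $g$ is only smooth, and $G$ is essential. If an open subset is conformally flat, then \eqref{eq:bracket} gives the embedding. So we assume that Theorems \ref{k:structure} and \ref{k:linear} apply. We write $\fr{isom}$ and $\fr{sim}$ for Lie algebras of affine isometries and similarities.

\subsection{Algebraic preparation}

The generalized null space of $\ad\fr a$ in $\fr g$ is a subalgebra which surjects onto $\fr g/\fr n$. So it contains a Levi factor $\fr k$, and its radical is the abelian algebra $\fr a\oplus\fr n^{\fr a}$. Replace $\fr a$ by a $\fr k$-invariant complement of $\fr n^{\fr a}$ in this radical. Then $[\fr k,\fr a]\subset\fr a\cap\fr n=0$.

Write $\fr k=\fr k_1\oplus\fr k_2$, where $\fr k_1$ is the kernel of the action on $\fr n$. Put $\fr c=\fr k_1\oplus\fr n$. Then $\fr g=(\fr k_2\oplus\fr a)\ltimes\fr c$, and $\fr k_2\oplus\fr a$ acts faithfully on $\fr n$. Let $\Pi$ be the projector of $\fr n$ onto the sum of the weight spaces with non-zero real part, extended by zero on $\fr k\oplus\fr a$. The algebra $\fr k_2\oplus\fr a$ acts through $\R\Pi\oplus\fr q$, where $\fr q$ commutes with $\Pi$ and is skew-symmetric for some Euclidean structure on $\fr n$. Let $\fr v=\fr q\cdot\fr n\subset[\fr g,\fr n]$. Then $\fr v$ has a $\Pi$-invariant complementary ideal in $\fr c$, on which $\fr q$ acts trivially.

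Consider the compact $G$-invariant set of points $x$ where $\fr c(x)$ is totally isotropic. Since $\fr n$ is central in $\fr c$ and essential, the argument of the previous subsection shows that it is non-empty. At such a point $\dim\fr c(x)\leq1$, so by \eqref{eq:bracket} the map $\iota=-\omega_{\hx}:\fr c\to\oo$ is an injective homomorphism.

We use the embedding theorem \cite[Thm.~4.1]{BFM} in the following form, as in \cite[\S5.2]{Pe23}. Let $\{e^{tY}\}\subset G$ preserve a probability measure on $M$, and let $\Delta$ be the $\R$-split part of $\ad Y$. Then for almost every $x$ and every $\hx$ over $x$, there is an $\R$-split $A\in\fr p$ such that $[A,\omega_{\hx}(Y')]=\omega_{\hx}(\Delta Y')$ for all $Y'\in\fr g$. Applying this on the compact set above, we choose $x$ and an $\R$-split $A\in\fr p$ with
\[
[A,\iota Y]=\iota(\Pi Y)\qquad(Y\in\fr c).
\]
If $\Pi=0$, we take $A=0$. If $\fr v=0$, then $\fr g$ embeds into $\R A\ltimes\iota(\fr c)$ and we are done. We assume now that $\fr v\neq0$.

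The elements of $\iota(\fr v)$ are nilpotent. Indeed, let $Y\in\fr n$ and $Y'\in\fr g$. The field $Y'+t[Y,Y']$ is conjugate to $Y'$ in $G$. The characteristic polynomial of $\omega(Y')$ descends to the compact manifold $M$, so the eigenvalues of $\omega_{\hx}(Y'+t[Y,Y'])$ are bounded in $t$. Hence $\iota[Y,Y']$ is nilpotent. These elements commute, and their span contains $\iota(\fr v)$.

Identify $\oo$ with $\Lambda^2\R^{2,n}$. By Theorem \ref{k:linear}, each non-zero element of $\iota(\fr v_x)$ has the form $\ell\wedge e$, with $\ell$ isotropic and $e\perp\ell$ space-like. Two independent such elements have a decomposable sum, so they can be written $w\wedge a$ and $w\wedge b$. They commute, which forces $w$ to be isotropic. So the line $\R\ell$ is the same for all of them. Its stabilizer in $\oo$ is $\fr{sim}(\R^{1,n-1})$, in which $\iota(\fr v_x)$ is the algebra of translations along a space-like subspace $E$.

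Each non-zero eigenspace of $\Pi$ in $\fr v$ has dimension at least $2$, so it meets $\fr v_x$. In particular $E\neq0$. The $\R$-split element $A$ normalizes $E$ and acts conformally on it, hence by a scalar $\mu$. So $\Pi=\mu$ on $\fr v$, and $\fr g$ embeds into
\[
\fr g^+=(\R\Pi\oplus\so(\fr v))\ltimes(\fr v\oplus\fr c/\fr v).
\]

\subsection{Case $\fr v_x=\fr v$}

The algebra $\iota(\fr c)$ contains $E$ and centralizes it. So it is the sum of $E$ and a subalgebra of $\fr{isom}(E^\perp)$. The element $A$ preserves the splitting $\R^{1,n-1}=E\times E^\perp$. Being semi-simple, it fixes a point, which we take as origin. Then $\so(E)$ commutes with $A$ and with $\fr{isom}(E^\perp)$. So $\R A+\so(E)+\iota(\fr c)$ is a copy of $\fr g^+$ in $\oo$.

\subsection{Case $\fr v_x\neq\fr v$}

Now $\fr v(x)$ is spanned by a light-like vector $\xi$. Since $A\in\fr p$, the algebra $\fr c_x$ is $\Pi$-invariant, and $\fr c/\fr v\simeq\fr c_x/\fr v_x$ equivariantly. Linear parts embed $\fr c_x$ into the annihilator of $\xi$ in $\fr{co}(T_xM)$, which is $\fr{sim}(\R^{n-2})$. The central subalgebra $\fr v_x$ is sent onto the translations along a subspace $E'\neq0$. Hence $\fr c_x$ is sent into $E'\oplus\fr{isom}(E'^\perp)$, and $\fr c/\fr v$ embeds into $\fr{isom}(E'^\perp)$.

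The linear part of $A$ is $\R$-split and preserves $\R\xi$. So it acts on $\fr{sim}(\R^{n-2})$ as $\mu$ times an infinitesimal homothety. Since $\dim\fr v+\dim E'^\perp=n-1$, we obtain
\[
\fr g^+\hookrightarrow\fr{sim}(\fr v\oplus E'^\perp)\simeq\fr{sim}(\R^{n-1})\subset\so(2,n).
\]
Theorem \ref{thm:embedding} is proved. \qed

\end{document}
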